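\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\coker}{coker}
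\DeclareMathOperator{\codim}{codim}

\title{The locus of hypersurfaces with an accumulating map\\ and a sharp gap for Fujita invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Geometric Manin's conjecture attributes pathological families of curves on a Fano variety $X$ to accumulating maps $Y\to X$. By work of Hase-Liu and of Jovinelly, Lehmann, and Riedl, a general hypersurface in $\PP^n$ of degree $d\le n-2$ has no such map. Using the minimal model program and Koszul cohomology, we determine the size of the set of smooth hypersurfaces that do have one. It is empty for $d\le n/2$. For $n/2<d\le n-2$ it has codimension exactly $\binom nd-d(n+1-d)$, and its unique largest component consists of the hypersurfaces containing an $(n-d)$-plane. Away from a set of the same codimension, the largest anticanonical Fujita invariant of a proper subvariety or non-trivial cover of $X$ is exactly $1-1/(n+1-d)$.
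\end{abstract}

\tableofcontents

\section{Introduction}

Geometric Manin's conjecture \cite{LT} describes the moduli spaces of curves on a Fano variety $X$ in terms of birational invariants. According to a theorem of Lehmann, Riedl, and Tanimoto \cite{LRT}, components of large degree that consist of non-free curves are accounted for by maps $Y\to X$ from varieties whose Fujita invariant is no smaller than that of $X$. To apply this to a given $X$, one must know whether such maps exist. Here we measure the set of smooth hypersurfaces for which they do, and we find the optimal bound on Fujita invariants outside a set of the same codimension.

We work over $\C$ and fix integers $n\ge3$ and $d\ge2$. Write $H$ for the hyperplane class of $\PP^n$ and $U_d$ for the space of smooth hypersurfaces of degree $d$ in $\PP^n$. A morphism is called generically finite if it is generically finite onto its image.

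\begin{defn}
Let $L$ be a big and nef divisor on a smooth projective variety $Y$ of positive dimension. The \textit{Fujita invariant} $a(Y,L)$ is the least $t\in\R$ for which $K_Y+tL$ is pseudo-effective. For singular $Y$ it is computed on a resolution. For a subvariety $Z\subset\PP^n$ we abbreviate $a(Z,H|_Z)$ to $a(Z)$.
\end{defn}

Thus $a(X)=n+1-d$ for $X\in U_d$, and a $k$-plane has Fujita invariant $k+1$. If $f\colon Y\to\PP^n$ is generically finite, the ramification formula gives
\begin{equation}\label{eq:ram}
a(Y,f^*H)\le a(f(Y)).
\end{equation}

\begin{defn}
A \textit{thin map} is a generically finite morphism $f\colon Y\to X$ from a projective variety of positive dimension which is not birational onto $X$. When $X$ is Fano, a thin map is \textit{accumulating} if $a(Y,-f^*K_X)\ge1$.
\end{defn}

The following conjecture is recorded in \cite{HL25}.

\begin{conjecture}[Tanimoto]\label{conj}
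Let $X\in U_d$. If $d\le n/2$, or if $d\le n-2$ and $X$ is general, then $a(Z)<a(X)$ for every proper subvariety $Z\subset X$.
\end{conjecture}

Hase-Liu \cite{HL24} proved this by the circle method when $n$ is exponentially large in $d$. He then showed in \cite[Theorem 4]{HL25} that a general or Fermat hypersurface with $d\ge5$ and $n\ge4d-6$ has no accumulating maps. Jovinelly, Lehmann, and Riedl \cite[Theorem 1.9]{JLR} used bend-and-break to settle the conjecture for general $X$ in the whole range $d\le n-2$. These theorems on general hypersurfaces do not say how large the set of excluded hypersurfaces is, nor how far below $a(X)$ the Fujita invariants lie.

To address both questions, for an integer $k$ we set
\[
B_k\coloneqq\{X\in U_d\colon\text{some thin map }f\colon Y\to X\text{ has }a(Y,f^*H)>k\}.
\]
For $k\ge1$, this contains the closed set $\Lambda_k\subset U_d$ of hypersurfaces containing a $k$-plane. If $d\le n$ and $k<\max\{2,n-d\}$, then lines and hyperplane sections show that $B_k=U_d$. Our main result treats all remaining values of $k$, and does not require $X$ to be Fano.

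\begin{thm}\label{thm:main}
Let $k\ge\max\{2,n-d\}$ be an integer. Then $B_k$ is constructible, and the following hold.
\begin{enumerate}
\item If $n\le2k$, then $B_k$ is empty.
\item If $n\le 2k+2$, then $B_k=\Lambda_k$.
\item If $n>2k$, then $\Lambda_k$ is irreducible,
\[
\codim B_k=\codim\Lambda_k=\binom{d+k}{k}-(k+1)(n-k)>0,
\]
and $B_k\setminus\Lambda_k$ has codimension at least $\binom{d+k}{k}$ in $U_d$.
\end{enumerate}
\end{thm}

The case $k=n-d$ concerns accumulating maps.

\begin{cor}\label{cor:acc}
Suppose $d\le n-2$, and let $\mathcal A\subset U_d$ be the set of hypersurfaces that admit an accumulating map.
\begin{enumerate}
\item If $d>n/2$, then the closure of $\mathcal A$ has codimension exactly $\binom nd-d(n+1-d)$. Its only component of this codimension is $\Lambda_{n-d}$, and any other component has codimension at least $\binom nd$.
\item Let $X\in U_d\setminus B_{n-d}$. This allows every $X$ if $d\le n/2$, and every $X$ outside a closed set of codimension $\binom nd-d(n+1-d)$ if $d>n/2$. Then
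\[
\max_{f\colon Y\to X\text{ thin}}a(Y,-f^*K_X)=1-\frac1{n+1-d}.
\]
\end{enumerate}
In particular, Conjecture \ref{conj} holds.
\end{cor}

\begin{proof}
We have $a(Y,f^*H)=(n+1-d)\,a(Y,-f^*K_X)$, so $\Lambda_{n-d}\subset\mathcal A\subset B_{n-d}$. Now apply Theorem \ref{thm:main}. The maximum in (ii) is attained by a smooth hyperplane section.
\end{proof}

\begin{rem}
Neither degree range can be enlarged. For $d\in\{n-1,n\}$, the inclusion of a line is accumulating. The Fermat hypersurface contains a linear space of dimension $\lfloor(n-1)/2\rfloor$, so among Fano Fermat hypersurfaces, those without accumulating maps are exactly those with $n\ge2d$. We do not claim that the lower bound for $\codim(B_k\setminus\Lambda_k)$ is optimal.
\end{rem}

The range of Poincar\'e duality in \cite[Theorem 6]{HL25} depends on an inexplicit constant $T>0$ such that non-free curves of degree $e$ have codimension at least $Te$. The gap in Corollary \ref{cor:acc} lets us take $T=1$ in genus zero.

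\begin{cor}
If $d\le n-2$ and $X\in U_d\setminus B_{n-d}$, then for every $e\ge1$ the non-free curves have codimension at least $e+1$ in $\Mor_e(\PP^1,X)$.
\end{cor}

\begin{proof}
A general member of a dominant family of rational curves on a smooth projective variety is free. Hence an irreducible family of non-free curves sweeps out a proper subvariety $Z\subset X$, and its general member lifts to a free curve $C$ on a resolution $Y$ of $Z$. The dimension of the family is then at most $-K_Y\cdot C+\dim Y\le(n-d)e+n-2$. Every component of $\Mor_e(\PP^1,X)$ has dimension at least $(n+1-d)e+n-1$.
\end{proof}

We now describe the proof of Theorem \ref{thm:main}. It does not go through dimension estimates for spaces of curves. If $a(Y,f^*H)>k$, then the minimal model program for $K_Y+kf^*H$ ends in a Mori fiber space, and the adjoint sections on a general fiber form a Cohen--Macaulay module. The Jacobian minors of $f$ give a Koszul cocycle for the partial derivatives of the equation of $X$ with values in this module. Comparing the degree of the cocycle with the depth of the module yields a bound that is valid on every smooth hypersurface.

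\begin{prop}\label{prop:bound}
Let $X\in U_d$ and let $f\colon Y\to X$ be generically finite, with $Y$ projective of dimension $m\ge1$. Then
\[
a(Y,f^*H)\le\max\{m+2-d,\ n-m\}.
\]
\end{prop}

This is proved in Section \ref{sec:koszul}. Together with the standard bound $a(Y,f^*H)\le m+1$, it is optimal in every dimension (Remark \ref{rem:sharp}).

\begin{rem}
The closest earlier result is due to Yu \cite[Theorem 1.4]{Yu}. In proving the de Jong--Debarre conjecture, he showed that a family of lines on $X$ sweeping out an $m$-dimensional variety $Z$ has dimension at most $\max\{2m-d-1,n-3\}$. Such a family has dimension at most $a(Z)+m-3$, so Proposition \ref{prop:bound} generalizes his inequality. Yu also studies the gradient map on the normal sheaf of $Z$, by means of Chern classes on the cone of lines through a point.
\end{rem}

Next we reduce from arbitrary thin maps to subvarieties of a very special kind.

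\begin{prop}\label{prop:covers}
Let $X\in U_d$. Every dominant thin map $f\colon Y\to X$ satisfies $a(Y,f^*H)\le\max\{2,n-d\}$.
\end{prop}

Let $k\ge\max\{2,n-d\}$. By Proposition \ref{prop:covers} and \eqref{eq:ram}, we have $X\in B_k$ if and only if some proper subvariety $Z\subset X$ has $a(Z)>k$. Call such a $Z$ \textit{$k$-minimal} if its dimension is as small as possible.

\begin{prop}\label{prop:minimal}
Let $k\ge\max\{2,n-d\}$, let $Z\subset X$ be $k$-minimal of dimension $m$, and let $P$ be its normalization. Then $P$ is a $\Q$-factorial terminal Fano variety of Picard number one, and $-K_P-kH|_P$ is ample. Moreover $k\le m\le(n-1)/2$, and $Z$ is a $k$-plane if $m=k$. Finally, $B_k$ is constructible.
\end{prop}

Section \ref{sec:reduction} contains the proofs of these two propositions. The idea of controlling a cover through the Fujita invariants of divisors comes from Sengupta \cite{Sen}. The use of boundedness of Fano varieties to obtain constructibility is due to Lehmann and Tanimoto; see \cite[Section 2]{HL25}.

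It remains to count the hypersurfaces that contain such a subvariety.

\begin{prop}\label{prop:codim}
Let $k\ge\max\{2,n-d\}$ and $n>2k$. Then $\Lambda_k$ is irreducible of codimension $\binom{d+k}k-(k+1)(n-k)>0$, and $B_k\setminus\Lambda_k$ has codimension at least $\binom{d+k}k$.
\end{prop}

This is established in Section \ref{sec:codim}. As in work of Clemens \cite{Cle}, Ein \cite{Ein}, and Voisin \cite{Voi96}, deforming $Z$ together with $X$ produces sections of its normal sheaf. We use these sections to enlarge the Koszul cocycle, and then show that the enlarged cocycle cannot exist. The statement and the algebraic tools are modeled on the theorem of Green \cite{Gre88,Gre89a} and Voisin \cite{Voi88} that, in degree at least five, surfaces containing a line form the largest component of the Noether--Lefschetz locus.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Constructibility is part of Proposition \ref{prop:minimal}. By the same proposition, any $X\in B_k$ has a $k$-minimal subvariety of dimension $m$ with $2k+1\le2m+1\le n$. This proves (i). If $n\le2k+2$, it forces $m=k$, which proves (ii). Part (iii) follows from Proposition \ref{prop:codim}.
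\end{proof}

\section{From large Fujita invariants to Koszul cohomology}\label{sec:koszul}

The goal of this section is Proposition \ref{prop:bound}. The notation introduced here is kept for the rest of the paper.

Let $\PP^n$ be the space of lines in a vector space $V$, let $S=\Sym V^*$, and let $F\in S_d$ be an equation of $X\in U_d$. Let $f\colon Y\to X$ be generically finite, with $Y$ smooth and projective of dimension $m\ge1$. Put $L=f^*H$ and $r=n-m$, and suppose that
\[
a(Y,L)>k\quad\text{for an integer }k\ge1.
\]
Choose general linear forms $\ell_0,\dots,\ell_k$, with divisors $D_0,\dots,D_k$ on $Y$, and set
\[
\Delta=\frac k{k+1}(D_0+\dots+D_k)\sim_\Q kL.
\]
By Bertini's theorem $(Y,\Delta)$ is klt, and $K_Y+\Delta$ is not pseudo-effective. By \cite[Corollary 1.3.3]{BCHM}, there is a $(K_Y+\Delta)$-minimal model program
\begin{equation}\label{eq:mmp}
Y=Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_s
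\end{equation}
ending in a Mori fiber space. Write $\pi_i\colon Y_i\to M_i$ for the extremal contraction at step $i$, $\rho_i$ for its ray, and $L_i$ for the pushforward of $L$. Each $Y_i$ is $\Q$-factorial, $(K_{Y_i}+kL_i)\cdot\rho_i<0$, and $\pi_i$ is birational exactly when $i<s$.

Let $P$ be a general fiber of $\pi_s$. It is klt, and $L_P\coloneqq L_s|_P$ is a $\Q$-Cartier Weil divisor. Since $L_s$ is big and $\pi_s$ has relative Picard number one, $L_P$ is ample. So are $-K_P-kL_P$ and $-K_P$. Define
\[
R=\bigoplus_{t\ge0}H^0(P,tL_P),\qquad\Omega=\bigoplus_{t\in\Z}H^0(P,K_P+tL_P).
\]
Pushing sections forward to $Y_s$ and restricting them to $P$ gives a graded homomorphism $S\to R$ and a graded $S$-linear map
\begin{equation}\label{eq:restrict}
\bigoplus_tH^0(Y,K_Y+tL)\longrightarrow\Omega.
\end{equation}
Any given non-zero section has non-zero image when $P$ is general.

\begin{lem}\label{lem:CM}
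The module $\Omega$ has the following properties.
\begin{enumerate}
\item $\Omega_t=0$ for $t\le k$, and $\dim P\ge k$.
\item $H^i(P,K_P+tL_P)=0$ for $0<i<\dim P$ and all $t\in\Z$, and $\Omega$ is a maximal Cohen--Macaulay $R$-module.
\item The sequence $\ell_0,\dots,\ell_k$ is $\Omega$-regular.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p=\dim P$. For $t\le k$ the divisor $K_P+tL_P$ is anti-ample, so $\Omega_t=0$. The rational map $P\dashrightarrow\PP^n$ is generically finite, so the Jacobian determinant of $p+1$ general linear forms, computed on the smooth locus of $P$, is a non-zero element of $\Omega_{p+1}$. This gives (i).

Kawamata--Viehweg vanishing \cite[Theorem 1-2-5]{KMM} states that a $\Q$-Cartier Weil divisor $D$ on $P$ has no higher cohomology if $D-K_P$ is ample. This gives the vanishing in (ii) for $t>0$. For $t\le0$ it applies to $D=-tL_P$, and we conclude by Serre duality, which holds for $\Q$-Cartier Weil divisors on klt varieties \cite[Corollaries 5.25 and 5.27]{KM}. Since $L_P$ is ample, $R$ is a finitely generated domain of dimension $p+1$, and $\Omega$ is a non-zero finite torsion-free $R$-module. Its local cohomology at the vertex vanishes in degrees $0$ and $1$, and equals $\bigoplus_tH^i(P,K_P+tL_P)$ in degree $i+1\ge2$. Hence $\Omega$ has depth $p+1$.

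For (iii), it is now enough to show that $\ell_0,\dots,\ell_k$ cut out a set of codimension $k+1$ in $\Spec R$. Let $D_i'$ be the pushforward of $D_i$ to $Y_s$. We use \cite[Theorem 18.22]{FA}: if $(W,\sum b_iE_i)$ is log canonical, with $K_W$ and the effective Weil divisors $E_i$ all $\Q$-Cartier, and if the $E_i$ have a common point, then $\sum b_i\le\dim W$. For a klt pair the inequality is strict, since the $b_i$ can be increased slightly.

Suppose that $D_0'\cap\dots\cap D_k'$ has a component of codimension $c$. The pair $(Y_s,\frac k{k+1}\sum D_i')$ is klt. Cutting it down to dimension $c$ by general very ample divisors, we find $k<c$. As $P$ is general, $P\cap D_0'\cap\dots\cap D_k'$ is therefore empty or of codimension at least $k+1$ in $P$. The vertex of $\Spec R$ has codimension $p+1\ge k+1$ by (i), so (iii) follows.
\end{proof}

Given a vector space $E$, a linear map $\phi\colon E\to S$, and an $S$-module $\Gamma$, we write $K^q(E;\Gamma)=\Hom(\bigwedge^qE,\Gamma)$ for the Koszul complex with differential
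\[
(\partial c)(e_0,\dots,e_q)=\sum_i(-1)^i\phi(e_i)\,c(e_0,\dots,\widehat{e_i},\dots,e_q).
\]
For $E=V$ we always take $\phi(v)=\partial_vF\in S_{d-1}$, the derivative of $F$ in the direction $v$.

The normal sheaf $N=\coker(T_Y\to f^*T_{\PP^n})$ has rank $r$. It comes with maps
\[
dF\colon N\to\OO_Y(dL),\qquad\det\colon{\textstyle\bigwedge^r}N\to\OO_Y(K_Y+(n+1)L),
\]
where the second is given by wedging with $\bigwedge^mT_Y$ and is generically an isomorphism. Since $\bigwedge^{r+1}N$ is torsion, any sections $\nu_0,\dots,\nu_r$ of twists of $N$ by multiples of $L$ satisfy
\begin{equation}\label{eq:cramer}
\sum_i(-1)^i\,dF(\nu_i)\det(\nu_0\wedge\dots\wedge\widehat{\nu_i}\wedge\dots\wedge\nu_r)=0.
\end{equation}
By the Euler sequence, each $v\in V$ defines $\nu_v\in H^0(Y,N(-L))$ with $dF(\nu_v)=f^*\partial_vF$, and these sections generate $N(-L)$. Set
\[
\eta(v_1,\dots,v_r)=\det(\nu_{v_1}\wedge\dots\wedge\nu_{v_r})\in H^0(Y,K_Y+(m+1)L).
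\]
By \eqref{eq:restrict} and \eqref{eq:cramer}, we may regard $\eta$ as a non-zero cocycle in $K^r(V;\Omega)$ with values in $\Omega_{m+1}$.

\begin{lem}\label{lem:depth}
If $k\ge m+2-d$, then every $\Omega$-regular sequence of linear forms has length at most $n-m$.
\end{lem}

\begin{proof}
Suppose there is one of length $r+1$. Since $X$ is smooth, suitable powers of its members lie in the ideal generated by the $\partial_vF$, and these powers again form an $\Omega$-regular sequence. By depth sensitivity of the Koszul complex \cite[Section 1.6]{BH}, $K^\bullet(V;\Omega)$ is exact in degrees at most $r$. Thus $\eta=\partial\theta$, where $\theta$ can be taken with values in $\Omega_{m+1-(d-1)}$. This space is zero by Lemma \ref{lem:CM}(i), contradicting $\eta\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
We may assume $Y$ is smooth. Put $k=\max\{m+2-d,n-m\}$. If $a(Y,L)>k$, then Lemmas \ref{lem:CM}(iii) and \ref{lem:depth} give $k+1\le n-m$, which is false.
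\end{proof}

\begin{rem}\label{rem:sharp}
For $1\le m\le n-2$, the largest value of $a(Z)$ over all $m$-dimensional subvarieties $Z$ of all $X\in U_d$ is exactly
\[
\max\bigl\{m+2-d,\ \min\{m+1,n-m\}\bigr\},
\]
and it is attained on the Fermat hypersurface. Indeed, smooth linear sections give $m+2-d$, and $m$-planes give $m+1$ when $2m<n$. When $2m\ge n$, put $b=n-m$ and choose $\zeta$ with $\zeta^d=-1$. The equations $x_{2i}=\zeta x_{2i+1}$ for $0\le i\le b-2$ cut out an $m$-dimensional cone $Z$ with vertex $\PP^{b-2}$ over a Fermat hypersurface in $n+3-2b\ge3$ variables. Blowing up the vertex gives a $\PP^{b-1}$-bundle, so $a(Z)\ge b$.
\end{rem}

\section{Reduction from thin maps to Fano subvarieties}\label{sec:reduction}

We obtain Propositions \ref{prop:covers} and \ref{prop:minimal} by examining the individual steps of the program \eqref{eq:mmp}.

\begin{proof}[Proof of Proposition \ref{prop:covers}]
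Let $k=\max\{2,n-d\}$, and let $f\colon Y\to X$ be dominant and generically finite, with $Y$ smooth and $a(Y,L)>k$. We must show that $f$ is birational. By \eqref{eq:ram} we have $n+1-d>2$, so $k=n-d$ and $n\ge4$.

We claim that $M_s$ is a point, and that every divisor contracted by \eqref{eq:mmp} is $f$-exceptional. If not, there are an index $i$ and a prime divisor $E\subset Y_i$ such that $E$ is covered by curves in $\rho_i$, we have $E\cdot\rho_i\le0$, and the strict transform of $E$ on $Y$ is not $f$-exceptional. For a contracted divisor this is clear. If $\dim M_s>0$, take the preimage of an ample divisor through a general point of $M_s$, and let $E$ be a component containing the fiber over that point.

Let $\bar E$ be the normalization of $E$. Choose a common resolution of $Y$ and $Y_i$ on which the strict transform $\tilde E$ of $E$ is smooth. Proposition \ref{prop:bound} with $m=n-2$ gives $a(\tilde E,L|_{\tilde E})\le k$, so $K_{\tilde E}+tL|_{\tilde E}$ is big for rational $t>k$. By the negativity lemma, the pullback of $L_i$ exceeds that of $L$ by an effective divisor that is exceptional over $Y_i$, and hence does not contain $\tilde E$. Pushing forward, we see that $K_{\bar E}+tL_i|_{\bar E}$ is $\Q$-linearly equivalent to an effective divisor. The different $(K_{Y_i}+E)|_{\bar E}-K_{\bar E}$ is effective \cite[Section 4.1]{Kol13}, so the same is true of $(K_{Y_i}+E+tL_i)|_{\bar E}$. But for $t$ close to $k$, this divisor is negative on the curves in $\rho_i$, which cover $E$. This proves the claim.

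Thus $K_{Y_s}+kL_s$ is anti-ample. Moreover, if $Y^0\subset Y$ is the open set on which $Y\dashrightarrow Y_s$ is an open immersion, then $f(Y\setminus Y^0)$ has codimension at least two in $X$. So does the set of points over which $f$ is not finite.

As $d\le n-2$, the hypersurface $X$ is covered by lines. A general member $\lambda$ of a covering family is free, and avoids both of these sets \cite[Proposition II.3.7]{Kol96}. The evaluation map of the family of free lines is smooth, so by generic smoothness $f^{-1}(\lambda)$ is a smooth curve. Let $C$ be one of its components, of genus $g$ and degree $\delta$ over $\lambda$. Then $N_{C/Y}=f^*N_{\lambda/X}$ has degree $\delta(n-1-d)$. Since $C\subset Y^0$, adjunction gives
\[
0>(K_Y+kL)\cdot C=2g-2-\delta(n-1-d)+\delta(n-d)=2g-2+\delta.
\]
Hence $\delta=1$ for every component, and $f$ is \'etale over a neighborhood of $\lambda$. Every non-zero effective divisor on $X$ is ample and so meets $\lambda$. By purity of the branch locus, the finite part of the Stein factorization of $f$ is therefore \'etale. Since $X$ is simply connected, $f$ is birational.
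\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minimal}]
Apply Section \ref{sec:koszul} to a resolution $f\colon Y\to Z$. Suppose inductively that $Y_i$ is terminal and that the induced map $f_i\colon Y_i\to Z$ is a morphism, so that $L_i=f_i^*H$. As $L_i$ is nef, $K_{Y_i}\cdot\rho_i<0$. If $L_i\cdot\rho_i=0$, then $f_i$ factors through $M_i$. In that case $\pi_i$ is birational, and $Y_{i+1}$ has the same two properties. We therefore reach an index $i$ at which these properties hold and $L_i\cdot\rho_i>0$.

We claim that $M_i$ is a point. The argument is the one Kawamata \cite{Kaw} used to bound lengths of extremal rays. If the claim fails, some fiber $\pi_i^{-1}(z)$ has dimension $j$ with $0<j<m$. Let $E$ be a $j$-dimensional component of this fiber and $\tilde E$ a resolution of $E$. Since $f_i$ is finite on the fiber, minimality of $Z$ and \eqref{eq:ram} give $a(\tilde E,L_i|_{\tilde E})\le k$.

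Take $j-1$ general hyperplanes of $\PP^n$. They cut out a klt variety $Y'\subset Y_i$, whose fiber over $z$ has dimension one, and a smooth connected curve $C\subset\tilde E$, which is the normalization of a component of that fiber. By adjunction on $\tilde E$ and on $Y_i$,
\[
\deg K_C\ge(j-1-k)\,L_i\cdot C>K_{Y'}\cdot C.
\]
Line bundles on a one-dimensional fiber extend over the henselization of the base \cite[21.9.12]{EGA}. So, after replacing $M_i$ by an \'etale neighborhood of $z$, we can find a line bundle $\mathcal L$ on $Y'$ that pulls back to $K_C$ on $C$ and has very large degree on the other curves in the fiber. Then $\mathcal L-K_{Y'}$ is relatively ample near $z$, and relative Kawamata--Viehweg vanishing \cite[Theorem 1-2-5]{KMM} gives $(R^1\pi_{i*}\mathcal L)_z=0$. On the other hand, this stalk surjects onto $H^1(C,K_C)\ne0$. Indeed, the map from $\mathcal L$ to the pushforward of $K_C$ has cokernel of finite support, and $R^2\pi_{i*}$ of any coherent sheaf on $Y'$ vanishes at $z$. This contradiction proves the claim.

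Consequently $i=s$, and the fiber $P$ of Section \ref{sec:koszul} is all of $Y_s$. It is $\Q$-factorial and terminal of Picard number one, and $-K_P-kL_P$ is ample. The birational morphism $P\to Z$ is finite because $L_P$ is ample, so it is the normalization.

Now $m+1$ general linear forms have no common zero on $P$, so by Lemma \ref{lem:CM}(ii) they form an $\Omega$-regular sequence. Since $m+2-d\le n-d\le k$, Lemma \ref{lem:depth} gives $m+1\le n-m$. We also have $m\ge k$ by Lemma \ref{lem:CM}(i). The geometric genus $g$ of a general curve section of $Z$ satisfies
\begin{equation}\label{eq:genus}
2g-2=(K_Y+(m-1)L)\cdot L^{m-1}<(m-1-k)\deg Z,
\end{equation}
because the intersection number can be computed on $P$. If $m=k$, this forces $\deg Z=1$.

Finally, terminal Fano varieties of a given dimension form a bounded family \cite{Bir}, so $\deg Z=L_P^m\le(-K_P)^m$ is at most a constant $c(n)$. Conversely, any subvariety whose resolution satisfies the inequality in \eqref{eq:genus} has Fujita invariant greater than $k$. Hence $B_k$ is the set of $X$ containing a subvariety of dimension between $1$ and $n-2$ and of degree at most $c(n)$ for which this inequality holds. The subvarieties of $\PP^n$ of degree at most $c(n)$ fall into finitely many families admitting simultaneous resolutions, and both sides of the inequality are constant in each family. By Chevalley's theorem, $B_k$ is constructible.
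\end{proof}

\section{Codimension of the loci of exceptional hypersurfaces}\label{sec:codim}

We turn to Proposition \ref{prop:codim}, and assume throughout that $k\ge\max\{2,n-d\}$ and $n>2k$. Minimal subvarieties of dimension $k$ or $k+1$ can be listed and counted directly. For those of larger dimension we return to the cocycle $\eta$.

\begin{lem}\label{lem:planes}
The locus $\Lambda_k$ is irreducible of codimension $\binom{d+k}k-(k+1)(n-k)>0$.
\end{lem}

\begin{proof}
We have $d\ge n-k>k\ge2$. The ratio $\binom{d+k}k/(k+1)$ increases with $k$, and at $k=2$ it is $(d+1)(d+2)/6>d$. Hence $\binom{d+k}k>(k+1)(n-k)$.

The pairs $(\Pi,F)$, with $\Pi$ a $k$-plane and $F\in S_d$ vanishing on $\Pi$, form a vector bundle over the Grassmannian. Its total space has dimension $\dim S_d-\binom{d+k}k+(k+1)(n-k)$. The Fermat example shows that $F$ is smooth for a general pair. It remains to see that the projection to $S_d$ is generically finite.

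Let $z_1,\dots,z_{n-k}$ be equations of $\Pi$ and write $F=\sum z_ig_i$. The tangent space to the fiber at $(\Pi,F)$ is the space of linear syzygies among the $g_i|_\Pi$, which are general forms of degree $d-1\ge2$. By Hochster and Laksov \cite{HoLa}, for such forms the map
\[
H^0(\Pi,\OO(1))^{n-k}\to H^0(\Pi,\OO(d)),\qquad(u_i)\mapsto\sum u_ig_i|_\Pi,
\]
has maximal rank. By the inequality above, it is injective.
\end{proof}

\begin{lem}\label{lem:next}
The hypersurfaces with a $k$-minimal subvariety of dimension $k+1$ lie in a closed subset of $U_d$ of codimension at least $\binom{d+k}k$.
\end{lem}

\begin{proof}
Let $Z$ be such a subvariety, of dimension $m=k+1$ and degree $e$, with normalization $P$. By minimality, $Z$ contains no $k$-plane. In particular $e\ge2$. By \eqref{eq:genus}, a general curve section $C$ of $P$ is a smooth rational curve. Lemma \ref{lem:CM}(ii) and Serre duality give $H^i(P,tL_P)=0$ for $0<i<m$ and all $t$, so the Koszul resolution of $\OO_C$ yields
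\[
h^0(P,L_P)=m-1+h^0(C,L_P|_C)=m+e.
\]
The complete linear system $|L_P|$ thus maps $P$ onto a variety $P'\subset\PP^{m+e-1}$ of minimal degree, and $Z$ is the image of $P'$ under a linear map with no base point on $P'$.

By the theorem of del Pezzo and Bertini \cite{EH}, $P'$ is a linear space, a rational normal scroll (possibly a cone), a quadric, or a cone over the Veronese surface. The first two contain $k$-planes and are excluded. This leaves finitely many possibilities for $P'$ up to projective equivalence, each spanning a space of dimension at most $k+4$. So $Z$ belongs to one of finitely many families of dimension at most $(k+5)(n+1)$.

A general projection of $Z$ to $\PP^{m+1}$ is a hypersurface of degree at least two. With $b=d+k$, the number of conditions that $Z$ imposes on $S_d$ is therefore at least
\[
\binom{d+m}m+\binom{d+m-1}m=\binom bk+2\binom b{k+1}.
\]
Proposition \ref{prop:minimal} gives $b\ge n\ge2k+3\ge7$. Hence $3\le k+1\le b/2$ and $k+5\le b$, and
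\[
2\binom b{k+1}\ge2\binom b3\ge b(b+1)\ge(k+5)(n+1).
\]
Subtracting the number of parameters from the number of conditions proves the lemma.
\end{proof}

The remaining case uses two theorems of Green, which we put in the form we need.

\begin{lem}\label{lem:restriction}
If $T\subset S_d$ is a subspace of codimension less than $\binom{d+k}k$, then $T$ surjects onto $(S/(y_1,\dots,y_k))_d$ for general linear forms $y_1,\dots,y_k$.
\end{lem}

\begin{proof}
Write the codimension as $\sum_{i=1}^d\binom{c_i}i$ with $c_d>\dots>c_1\ge0$, where $\binom ci=0$ for $c<i$. Green's hyperplane restriction theorem \cite{Gre89b} states that the restriction of $T$ to a general hyperplane has codimension at most $\sum_i\binom{c_i-1}i$. Our hypothesis means that $c_d<d+k$, so the new codimension is less than $\binom{d+k-1}d$. After $k$ restrictions it is less than $\binom dd=1$.
\end{proof}

\begin{lem}\label{lem:green}
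Let $A=\C[x_0,x_1,x_2]$ and $W=A_d$. If $q\ge0$ and $q+t\le2d$, then the Koszul complex
\[
\Hom({\textstyle\bigwedge^{q-1}}W,A_{t-d})\to\Hom({\textstyle\bigwedge^{q}}W,A_t)\to\Hom({\textstyle\bigwedge^{q+1}}W,A_{t+d})
\]
is exact in the middle.
\end{lem}

\begin{proof}
This is the complex of global sections of an exact complex on $\PP^2$ with terms $\bigwedge^iW^*\otimes\OO(t+(i-q)d)$. Line bundles on $\PP^2$ have no $H^1$. The hypercohomology spectral sequence therefore identifies the cohomology in question with the cohomology of the row of $H^2$'s at $i=q-3$. This is zero if $q<3$. Otherwise it is Serre dual to the homology of
\[
{\textstyle\bigwedge^{p+1}}W\otimes A_{l-d}\to{\textstyle\bigwedge^{p}}W\otimes A_l\to{\textstyle\bigwedge^{p-1}}W\otimes A_{l+d},
\]
where $p=q-3$ and $l=3d-t-3$. By \cite[Theorem 2]{Gre88}, this homology vanishes when $l\ge p+d$, that is, when $q+t\le2d$.
\end{proof}

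\begin{proof}[Proof of Proposition \ref{prop:codim}]
Lemma \ref{lem:planes} gives the first assertion. Suppose that the closure of the constructible set $B_k\setminus\Lambda_k$ has a component of codimension less than $\binom{d+k}k$, and let $\Sigma\subset S_d$ be the cone over it. Take a very general $F\in\Sigma$, with zero locus $X$, and let $T\subset S_d$ be the tangent space of $\Sigma$ at $F$. Then $X\in B_k\setminus\Lambda_k$ and $\codim T<\binom{d+k}k$. By Proposition \ref{prop:minimal} and Lemma \ref{lem:next}, a $k$-minimal subvariety $Z\subset X$ has dimension $m\ge k+2$. Let $f\colon Y\to Z$ be a resolution, and form $P$, $\Omega$, $N$, and $\eta$ as in Section \ref{sec:koszul}. We saw in Section \ref{sec:reduction} that $P$ is the normalization of $Z$, and that $m+1$ general linear forms are $\Omega$-regular.

First we note that
\begin{equation}\label{eq:lift}
\text{for every }G\in T\text{ there is }\nu\in H^0(Y,N)\text{ with }dF(\nu)=f^*G.
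\end{equation}
To see this, consider pairs consisting of a form in $\Sigma$ and a morphism from a smooth projective variety to its zero locus. They fall into countably many families. After stratifying, we may assume that the base of each family maps to $\Sigma$ either smoothly or non-dominantly. Since $F$ is very general, $(F,f)$ lies in a family of the first kind. Hence $(Y,f)$ has a first-order deformation mapping into $\{F-\varepsilon G=0\}$, and its class in $H^0(Y,N)$ is the required $\nu$.

Next choose general linear forms $y_1,\dots,y_k,x_0,x_1,x_2$. As $k+3\le m+1$, they form an $\Omega$-regular sequence. Thus
\[
\bar\Omega\coloneqq\Omega/(y_1,\dots,y_k)\Omega
\]
is a graded free module, possibly of infinite rank, over $A=\C[x_0,x_1,x_2]$. By Lemma \ref{lem:CM}(i), its generators have degree at least $k+1$. A non-zero value of $\eta$ does not vanish identically on the general linear section $\{y_1=\dots=y_k=0\}$ of $P$. So the image $\bar\eta$ of $\eta$ in $K^r(V;\bar\Omega)$ is non-zero.

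Let $W=A_d$, and let $\phi\colon W\to S$ be the inclusion. By Lemma \ref{lem:restriction} and \eqref{eq:lift}, we can choose, linearly in $w\in W$, a form $G_w\in T$ congruent to $w$ modulo $(y_1,\dots,y_k)$ and a section $\nu_w\in H^0(Y,N)$ with $dF(\nu_w)=f^*G_w$. For vectors $e_1,\dots,e_r$, each lying in $V$ or in $W$, let $\xi(e_1,\dots,e_r)$ be the image of $\det(\nu_{e_1}\wedge\dots\wedge\nu_{e_r})$ in $\bar\Omega$. By \eqref{eq:cramer}, this defines a cocycle $\xi\in K^r(V\oplus W;\bar\Omega)$. Its components are
\[
\xi_q\in\Hom\bigl({\textstyle\bigwedge^{r-q}}V\otimes{\textstyle\bigwedge^q}W,\ \bar\Omega_{m+1+q}\bigr)\qquad(0\le q\le r),
\]
and $\xi_0=\bar\eta$.

We claim that $K^\bullet(W;\bar\Omega)$ is exact at $\Hom(\bigwedge^qW,\bar\Omega_{m+1+q})$ for $0\le q\le r$. By freeness, this reduces to exactness of $K^\bullet(W;A)$ at $\Hom(\bigwedge^qW,A_t)$ for $t\le m+q-k$. For such $t$,
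\[
q+t\le2r+m-k=2n-m-k\le2(n-k)\le2d,
\]
so Lemma \ref{lem:green} applies.

Now write the differential of $K^\bullet(V\oplus W;\bar\Omega)$ as $\partial_V+\partial_W$. The non-zero component $\xi_q$ with $q$ largest is $\partial_W$-closed, hence $\partial_W$-exact by the claim. Subtracting the total coboundary of a homogeneous primitive removes this component and changes only $\xi_{q-1}$, which keeps its degree. By descending induction on $q$, the cocycle $\xi$ is a coboundary. Restricting to $\bigwedge^rV$, we obtain $\bar\eta=\partial_V\theta$ for some $\theta\in K^{r-1}(V;\bar\Omega)$ with values in $\bar\Omega_{m+2-d}$. But $m+2-d\le n-d\le k$, so $\bar\Omega_{m+2-d}=0$. Thus $\bar\eta=0$, a contradiction.
\end{proof}

\end{document}
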